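\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fac}{\textup{\textsc{Factor}}}
\newcommand{\Rel}{\textup{\textsc{Relations}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}

\begin{document}

\title[Equivalence of indefinite forms]{Equivalence of indefinite integral forms in quantum polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

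\begin{abstract}
We show that an integral equivalence between two indefinite quadratic forms in at least three variables, or between two indefinite binary hermitian forms, can be found in quantum polynomial time. So can an integer point on an indefinite affine quadric in at least four variables. Anisotropic forms are included, and no unproved hypothesis is used. In five or more variables, finding an equivalence is as hard as factoring and no harder, under classical randomized reductions.
\end{abstract}
\maketitle

\section{Introduction}

Gauss decided whether two indefinite binary quadratic forms are equivalent by running through a cycle of reduced forms, and Conway's river \cite{Co} is a picture of that cycle. Bestvina and Savin \cite{BS} found the corresponding picture for an indefinite anisotropic binary hermitian form $f$ over an imaginary quadratic field. It is a plane, the ocean, on which the unitary group of $f$ acts with compact quotient. By searching this quotient one can classify forms and produce the transformations between them. Its area, however, grows roughly like the discriminant of $f$, so the search takes time exponential in the number of digits of $f$. For the river this cannot be helped, since the shortest transformation may itself have exponentially many digits \cite{La}. Our aim is to show that for the ocean, and for quadratic forms in any number $n\geq 3$ of variables, the search can be avoided.

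By a theorem of Eichler, the class of an indefinite form in $n\geq 3$ variables is its spinor genus. Thus \emph{deciding} equivalence comes down to local computations. The proof rests on strong approximation and does not exhibit a transformation, and Conway and Sloane \cite[Ch.~15, \S 11]{CS} list finding one as a separate problem. Siegel's search bounds \cite{Si} give an algorithm; see \cite{GS} for general quadratic equations. Li and Margulis \cite{LM}, after Dietmann \cite{Di}, proved Masser's conjecture that for fixed $n$ some transformation has entries bounded by a polynomial in the coefficients. To search such a range still takes exponential time.

Hartung and Schnorr \cite{HS} based cryptographic schemes on the difficulty of the anisotropic case. (Their NP-hardness results concern transformations obeying a prescribed size bound, which we do not impose.) Kirschmer, Ling and Sadreddin \cite{KLS} recently gave a polynomial time decision procedure for the forms arising in an isotropic scheme. A close relative of our problem is to find a generator of a principal ideal in an indefinite quaternion algebra \cite{KV}. Here the best running time known to us is that of Page \cite{Pa}, which is subexponential and heuristic.

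We reduce everything to one equation $N(u)=m(y)$, where $N$ is the norm of an imaginary quadratic field and $m$ is a quadratic polynomial in two variables. The idea of solving such an equation by choosing $y$ at random is taken from the algorithm of Kohel, Lauter, Petit and Tignol \cite{KLPT} for definite quaternion algebras of prime discriminant. Wesolowski \cite{We} made that algorithm rigorous under the generalized Riemann hypothesis, and he also imposes a divisor on the right side in order to reach every ideal class. Both works depend on a quadratic field of very small discriminant, which a general anisotropic form does not provide. We handle arbitrary fields and arbitrary congruence conditions, unconditionally.

All forms are nondegenerate. Running times are measured against the binary length of the input, and the number of variables is not fixed.

\begin{main}
Each of the following can be done by a quantum algorithm in polynomial time, with bounded probability of error.
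\begin{enumerate}
\item Given two indefinite integral quadratic forms in $n\geq 3$ variables, decide whether they are equivalent, and if so write down a matrix in $\GL_n(\Z)$ that transforms one into the other.
\item Given an indefinite integral quadratic form $Q$ in $n\geq 4$ variables, an integer $t\neq 0$ and a residue class in $\Z^n$, decide whether $Q(x)=t$ has a solution in that class, and if so write one down.
\item Given an imaginary quadratic field with ring of integers $A$ and two indefinite integral binary hermitian forms over it, decide whether they are equivalent, and if so write down a transformation in $\GL_2(A)$.
\end{enumerate}
A classical randomized algorithm with a factoring oracle suffices for \textup{(1)} and \textup{(2)} if $n\geq 5$, and for \textup{(3)} if the field is fixed. Conversely, factoring reduces to \textup{(1)} in randomized polynomial time, for every fixed $n\geq 3$.
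\end{main}

The entries of the answer are written out in full; no compact representation is involved. Applied to the reduced norm, part (2) finds generators of principal ideals in indefinite quaternion orders over $\Z$. We do not know whether factoring alone suffices for all anisotropic ternary and quaternary forms (see Corollary \ref{ternary}), and we do not treat (2) for $n=3$. No attempt is made to keep the exponents small.

Section \ref{S:plan} explains the method and Section \ref{S:arith} collects the tools. The norm equation is solved in Section \ref{S:norms}. We deduce (2) in Section \ref{S:quadrics}, (1) in Section \ref{S:main} and (3) in Section \ref{S:herm}. The reduction from factoring is in Section \ref{S:factor}.

\section{A norm equation}\label{S:plan}

Let $k$ be an imaginary quadratic field with discriminant $D$, ring of integers $A$, norm $N$ and Dirichlet character $\chi$. Let
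\[
m(y)=b_1y_1^2+b_2y_2^2+c,\qquad b_1,b_2,c\in\Z,\quad b_1>0,\quad b_2c\neq 0 .
\]
We want to solve $N(u)=m(y)$ with $u\in A$ and $y\in\Z^2$ in given classes modulo an integer $q$.

One might choose $y$ at random, factor $m(y)$, and write it as the norm of an ideal. The ideal then has to lie in one particular class of the ray class group $\Cl_q$ of $k$ modulo $q$. This group is exponentially large, so the attempt almost always fails. We repair it in three steps.
\begin{itemize}
\item The values of $m$ are norms of ideals reasonably often, in every admissible residue class of $y$. The frequency depends on $L(1,\chi)$. We will have two fields to choose from, and one of them has no Siegel zero.
\item By restricting $y$ we can force $m(y)$ to be divisible by the norm of any chosen ideal $\fM$. Replacing a divisor of $\fM$ by its conjugate keeps the norm and changes the class. If $\fM$ is a product of short representatives of the classes $\fg,\fg^2,\fg^4,\dots$, then its divisors reach every power of $\fg$.
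\item We need no generators of $\Cl_q$ in advance. A failed attempt produces a class outside the subgroup reached so far. Adding it to $\fM$ at least doubles the subgroup, so there are few failures.
\end{itemize}

\section{Arithmetic}\label{S:arith}

For a rational quadratic space $(V,Q)$ put $b(x,y)=Q(x+y)-Q(x)-Q(y)$. The reflection in $v$ is $\tau_v(x)=x-b(x,v)v/Q(v)$, and its spinor norm is $Q(v)$. Lattices have full rank, and a subscript $p$ denotes completion. We refer to \cite{OM} for the standard theory.

An object is \emph{small} if its binary length is polynomial in that of the input. A nonzero $p$-adic number is \emph{controlled} if the absolute value of its valuation is polynomially bounded. The $p$-adic numbers that we compute arise from small rational numbers through Hensel's lemma and field operations, and we divide only by controlled numbers. They can therefore be computed to any polynomial precision in polynomial time. The word \emph{close} always refers to a sufficiently high polynomial precision.

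Our algorithms are classical and randomized, and they may call two oracles.
\begin{itemize}
\item \Fac: factor an integer.
\item \Rel: given $D$, $q>1$ and integral ideals prime to $q$, find a basis for the lattice of relations among their classes in $\Cl_q$.
\end{itemize}
For $\alpha\in k^\times$, the congruence $\alpha\equiv1\pmod q$ means that $\alpha\in 1+qA_p$ for all $p\mid q$.

\begin{lemma}\label{ray}
The group $\Cl_q$ has order at most $|D|q^2$. Given an integral ideal $\fg$ prime to $q$, one can find in polynomial time an $\alpha\equiv 1\pmod q$ such that $\alpha\fg$ is integral, has norm at most $|D|q^2$, and depends only on the class of $\fg$.
\end{lemma}
\begin{proof}
The first statement holds because the class number is at most $|D|$. The integral ideals in the class of $\fg$ are the $\alpha\fg$ with $\alpha\in 1+q\fg^{-1}$. The lattice $\mathfrak l=q\fg^{-1}$ has covolume $\frac12\sqrt{|D|}N(\mathfrak l)$ and minimal norm at least $N(\mathfrak l)$, so its squared covering radius is at most $|D|N(\mathfrak l)$. Find the elements $\alpha$ of least norm in the coset, which is a closest vector problem in the plane. Among the resulting ideals take the one whose Hermite normal form comes first.
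\end{proof}

We call $\alpha\fg$ the \emph{reduced} ideal of the class. Thus the elements of $\Cl_q$ have unique small names and can be multiplied in polynomial time. In a finite abelian group given in this way, the relations among any elements can be found in quantum polynomial time \cite{Ki,CvD}. So can the factors of an integer \cite{Sh}. It is therefore enough to prove the Main Theorem with the two oracles in place of a quantum computer.

Besides standard linear algebra, lattice reduction and square roots modulo primes, we use two known algorithms.
\begin{enumerate}[(a)]
\item With \Fac, one can decide in polynomial time whether a rational ternary form is isotropic, and find a zero if it is \cite{IS,Sim}.
\item Given integral Gram matrices $G,G'$, a prime $p$ and $j\geq 1$, one can decide whether $G$ and $G'$ are equivalent over $\Z_p$, and if so find $U\in\GL_n(\Z/p^j)$ with $U^tGU\equiv G'\pmod{p^j}$. This takes randomized time polynomial in $j$ and the length of the input \cite{DH}. (Any quadratic nonresidue can replace the least one in the canonical form used there.)
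\end{enumerate}

\begin{lemma}\label{local}
Let $C$ be a coset of a lattice in $V$, let $t\in\Q^\times$, and let $p$ be a prime. In polynomial time one can decide whether $Q(x)=t$ has a solution in $C_p$, and compute one if it does.
\end{lemma}
\begin{proof}
Write $C=z+L$ and choose $\mu\geq 1$ with $\mu z\in L$. After scaling, $t\in\Z$ and $Q$ is integer valued on $\Z z+L$. Starting from $C_p=z_0+L_0$, we construct nested cosets $z_i+L_i$, each containing all solutions, such that
\[
P_i(w)=p^{-i}\bigl(Q(z_i+w)-t\bigr)
\]
has coefficients in $\Z_p$ with respect to a basis of $L_i$.

The search for a nonsingular zero of $P_i$ modulo $p$ is elementary: complete squares if $p$ is odd, and examine each hyperplane on which a partial derivative equals $1$ if $p=2$. If there is one, apply Hensel's lemma. Otherwise all solutions reduce to singular zeros. The partial derivatives are affine functions, and $P_i$ is affine modulo $p$ on the set where they vanish. So the singular zeros form an affine subspace. If it is empty, there is no solution. If not, its preimage is a coset $z_{i+1}+L_{i+1}$ with
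\[
L_{i+1}=\{w\in L_i : b(w,L_i)\subseteq p^{i+1}\Z_p,\ Q(w)\in p^{i+1}\Z_p\},
\]
and $P_{i+1}$ is again integral.

This formula gives $pL_i\subseteq L_{i+2}$, so $p^iL_0\subseteq L_{2i}$. Put $x=z_{2i}$. Since $P_{2i}$ is integral, $b(x,L_0)\subseteq p^i\Z_p$ and $Q(x)\equiv t\pmod{p^{2i}}$. As $b(x,\mu x)=2\mu Q(x)$, we get $p^i\mid 2\mu t$. Hence the process stops after polynomially many steps.
\end{proof}

The \emph{type} of $g\in O(V_p)$ is the pair consisting of its determinant and its spinor norm. Types form an $\mathbb F_2$-vector space with at most $16$ elements.

\begin{lemma}\label{reflect}
Let $g\in O(V_p)$ have entries whose valuations are polynomially bounded below. From a matrix close to $g$ one can compute small vectors $v_1,\dots,v_r\in V$, with $r\leq 2n$, such that $\tau_{v_1}\cdots\tau_{v_r}$ is close to $g$ and has the same type.
\end{lemma}
\begin{proof}
Work in an orthogonal basis $e_1,\dots,e_n$. Let $\epsilon$ be a diagonal matrix of signs, so a product of some of the $\tau_{e_i}$. The $i$-th leading principal minor $m_i$ of $1-g\epsilon$ depends only on the first $i$ signs, and its values for the two choices of the $i$-th sign add up to $2m_{i-1}$. So we can choose the signs with $v_p(m_i)\leq v_p(2^i)$ for all $i$.

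Put $h_0=g\epsilon$, $w_i=(1-h_{i-1})e_i$ and $h_i=\tau_{w_i}h_{i-1}$. With $\phi=1-h_{i-1}$ one computes
\[
Q(w_i)=b(\phi e_i,e_i),\qquad (1-h_i)x=\phi x-\frac{b(\phi x,e_i)}{b(\phi e_i,e_i)}\,\phi e_i .
\]
This is Gaussian elimination on $1-g\epsilon$, with pivots $m_i/m_{i-1}$. Hence $h_n=1$ and $g=\tau_{w_1}\cdots\tau_{w_n}\epsilon$. The entries of $w_i$ are minors divided by $m_{i-1}$, and $Q(w_i)=2Q(e_i)m_i/m_{i-1}$ is controlled. Replace each $w_i$ by a close rational vector.
\end{proof}

\section{Norms}\label{S:norms}

We keep the notation of Section \ref{S:plan}. The first proposition is proved by Estermann's method for divisor sums. The point is that its dependence on the coefficients is polynomial.

\begin{prop}\label{sample}
Let $E$ and $R$ be positive integers with $2Db_1b_2cE\mid R$. Suppose that $m(y^0)=En_0$, where $n_0$ is an integer prime to $R$ and $\chi(n_0)=1$. With \Fac, one can find a small $y\equiv y^0\pmod{ER}$ and an integral ideal of norm $m(y)/E$, in expected time polynomial in the length of the data and in $1/L(1,\chi)$.
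\end{prop}
\begin{proof}
Put $F(z)=m(y_1^0+ER^2z_1,\;y_2^0+ERz_2)/E$. This is an integral polynomial, and $F(z)\equiv n_0\pmod R$. Its quadratic part is $\beta_1z_1^2+\beta_2z_2^2$ with $\beta_1\geq 36|\beta_2|$. Let $H$ exceed $R$, the absolute values of the coefficients of $F$, and a large absolute constant. Put $Y=H^{10}$. On the square $\Omega=[Y,2Y]^2$ we have
\[
\tfrac12\beta_1Y^2\leq F\leq 5\beta_1Y^2\leq Y^3 .
\]
Let $r(n)=\sum_{s\mid n}\chi(s)$ be the number of ideals of norm $n$. We show that $r(F(z))>0$ for a proportion $\gg L(1,\chi)^2(\log H)^{-O(1)}$ of the integer points of $\Omega$. It then suffices to sample $z$ and factor $F(z)$. All implied constants are absolute, $d(s)$ is the divisor function, and $s$ always runs over positive integers prime to $R$.

\smallskip
\emph{Exponential sums.} For $h\in\Z^2$ let $S(h,s)$ be the sum of $e^{2\pi i h\cdot z/s}$ over the solutions of $F(z)\equiv 0\pmod s$. Let $\chi'$ be the Kronecker symbol of $-b_1b_2$. Suppose that $s=p^l$. Changing variables from $z$ to $y$ replaces $F$ by $m$. It multiplies the sum by a root of unity and the coordinates of $h$ by units. Detect $m(y)\equiv 0$ by additive characters, and evaluate the Gauss sums in $y$. The resulting sum is
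\[
\sum_{0\leq j\leq l,\ p^j\mid h}\chi'(p)^{l-j}\,p^j\,K(c,\kappa_j;p^{l-j}),
\qquad \kappa_j=-\frac{h_1^2/b_1+h_2^2/b_2}{4p^{2j}},
\]
where $K$ is the Kloosterman sum. Since $p\nmid c$, Weil's bound \cite[Ch.~11]{IK} gives $|K(c,\kappa;p^i)|\leq (i+1)p^{i/2}$. For $h=0$ the Kloosterman sums are Ramanujan sums. By the Chinese remainder theorem,
\[
|S(h,s)|\leq d(s)^2s^{1/2}\gcd(h_1,h_2,s)^{1/2},\qquad
\rho(s):=S(0,s)=s\prod_{p\mid s}\Bigl(1-\frac{\chi'(p)}p\Bigr).
\]

\smallskip
\emph{First moment.} Fix a nonzero smooth function $0\leq w\leq 1$ supported in $[1,2]^2$. Fix also a smooth $\psi$ on $(0,\infty)$ with $\psi(x)+\psi(1/x)=1$ and $\psi(x)=0$ for $x\geq 2$. If $\chi(n)=1$, then $r(n)=2\sum_{s\mid n}\chi(s)\psi(s/\sqrt n)$. Put $W_s(z)=w(z/Y)\psi(s/\sqrt{F(z)})$. By Poisson summation,
\[
\Sigma_1:=\sum_z w(z/Y)\,r(F(z))
=2\sum_{s\leq 5\sqrt HY}\frac{\chi(s)}{s^2}\sum_{h\in\Z^2}\widehat W_s(h/s)\,S(h,s).
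\]
The derivatives of $W_s$ of order $i\leq 3$ are $O(Y^{-i})$, so $\widehat W_s(\xi)\ll Y^2(1+Y|\xi|)^{-3}$. Also $\sum_{h\neq0}(1+|h|/X)^{-3}\ll X^2$ for every $X>0$. Sorting $h$ by $a=\gcd(h_1,h_2,s)$, we see that the terms with $h\neq 0$ contribute
\[
\ll\sum_{s\leq 5\sqrt HY}d(s)^2s^{1/2}\sum_{a\mid s}a^{-3/2}\ll HY^{8/5}=Y^2H^{-3}.
\]
The terms with $h=0$ give $2\int w(z/Y)\Lambda(\sqrt{F(z)})\,dz$. Here, writing $\chi_R$ for the character modulo $R$ induced by $\chi$,
\[
\Lambda(Z)=\sum_s\frac{\chi(s)\rho(s)}{s^2}\psi(s/Z)
=\sum_{a\geq1}\frac{\mu(a)\chi'(a)\chi_R(a)}{a^2}\sum_{l\geq1}\frac{\chi_R(l)}{l}\psi(al/Z).
\]
By partial summation the inner sum is $L(1,\chi_R)+O(R\min(1,a/Z))$. Hence
\[
\Lambda(Z)=L(1,\chi_R)\prod_{p\nmid R}\Bigl(1-\frac{\chi(p)\chi'(p)}{p^2}\Bigr)+O\Bigl(\frac{R\log Z}{Z}\Bigr).
\]
Now $L(1,\chi_R)\geq L(1,\chi)\varphi(R)/R\gg L(1,\chi)/\log H$, and $L(1,\chi)\gg H^{-1/2}$ by the class number formula. The errors are therefore negligible, and $\Sigma_1\gg Y^2L(1,\chi)/\log H$.

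\smallskip
\emph{Second moment.} We use van der Corput's device. An integer $n\leq Y^3$ has at most two prime factors greater than $Y$. Write the rest of $n$ as a product of as few factors $\leq Y$ as possible. Any two of these have product greater than $Y$, so there are at most five. Thus $d(n)\leq 4d(s)^5$ for some divisor $s\leq Y$ of $n$. Since $\rho(s)\leq s\,d(s)$,
\[
\Sigma_2:=\sum_{z\in\Omega}r(F(z))^2\ll\sum_{s\leq Y}d(s)^{10}\rho(s)\frac{Y^2}{s^2}\ll Y^2(\log Y)^{O(1)}.
\]
By the Cauchy--Schwarz inequality, at least $\Sigma_1^2/\Sigma_2$ points have $r(F(z))>0$.
\end{proof}

\begin{prop}\label{key}
Let $q$ be a positive multiple of $2Db_1b_2c$, let $0\neq u_0\in A$, and let $y^0\in\Z^2$. Write $(u_0)=\fa\fb$, where $\fa$ is supported on the primes dividing $q$ and $\fb$ is prime to $q$. Assume that
\begin{equation}\label{hyp}
m(y^0)\equiv N(u_0)\pmod{4qN(\fa)} .
\end{equation}
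Then one can find a small solution of $N(u)=m(y)$, with $y\equiv y^0\pmod q$, of each of the following kinds.
\begin{enumerate}
\item $u\in k$, using only \Fac.
\item $u\in A$ and $u\equiv u_0\pmod q$, using \Fac\ and \Rel.
\item $u\in A$ and $u\equiv(\beta/\bar\beta)^2u_0\pmod q$ for a known $\beta\in A$ prime to $q$, using only \Fac.
\end{enumerate}
The expected time is polynomial in the length of the data and in $1/L(1,\chi)$ for \textup{(1)} and \textup{(2)}. For \textup{(3)} it is polynomial in the length of the data and in $|D|$.
\end{prop}

Note that \eqref{hyp} holds if, at each $p\mid q$, the pair $(u_0,y^0)$ is close to an integral $p$-adic solution $(u_p,y_p)$ with $N(u_p)$ controlled.

\begin{proof}
Let $\fM$ be a small integral ideal prime to $q$. We first find $y\equiv y^0\pmod q$, an element $u'\in k$, and integral ideals $\fn,\fg$ prime to $q$, such that
\begin{equation}\label{step}
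N(u')=m(y),\qquad u'/u_0\equiv 1\pmod q,\qquad (u')=\fa\,\fn\,\fM\,\bar\fg/\fg .
\end{equation}
Taking $\fM=A$ then proves (1).

Put $M=N(\fM)$ and $E=N(\fa)M$. If $p\mid M$, then $p\nmid 2b_1b_2c$. So $m$ has a nonsingular zero modulo $p$, and it takes the value $M$ on $\Z_p^2$. Hence we can change $y^0$, within its class modulo $4qN(\fa)$, so that $m(y^0)=En_0$ with $n_0$ prime to $M$. By \eqref{hyp}, $Mn_0\equiv N(\fb)\pmod{4q}$. Thus $n_0$ is prime to $q$ and $\chi(n_0)=1$. Proposition \ref{sample}, with $R=4qE$, gives $y$ and $\fn$ with $m(y)=N(\fa\fn\fM)$.

The positive number $\sigma=m(y)/N(u_0)$ is the norm of $\fn\fM\fb^{-1}$, so it is a local norm at each $p\nmid q$. It is also congruent to $1$ modulo $4q$. Hence at each $p\mid q$ it is the square of some $\sigma_p\in 1+q\Z_p$. By Hasse's theorem $\sigma=N(w)$ for some $w\in k$, which we find by (a).

For $p\mid q$ the element $\zeta_p=\sigma_p/w$ has norm $1$. Since $N(1+\zeta_p)+N(1-\zeta_p)=4$, one of the elements $1+\zeta_p$ and $\sqrt D(1-\zeta_p)$ has controlled norm. Call it $\xi_p$. Then $\zeta_p=\xi_p/\bar\xi_p$. Choose $\xi\in k$ close to all the $\xi_p$, and put $u'=u_0w\xi/\bar\xi$. This gives the first two conditions in \eqref{step}. The ideal $(u')(\fa\fn\fM)^{-1}$ is prime to $q$ and has norm $1$. It therefore equals $\bar\fg/\fg$, where $\fg$ is its denominator.

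Now suppose that we can write
\begin{equation}\label{absorb}
\fg=(\alpha)\,\fd,\qquad \fd\mid\fM .
\end{equation}
Then $u=u'\alpha/\bar\alpha$ has norm $m(y)$ and generates the \emph{integral} ideal $\fa\fn\fM\bar\fd/\fd$. Moreover $u\equiv u_0\alpha/\bar\alpha\pmod q$.

To prove (2), let $J=\lceil\log_2(|D|q^2)\rceil$. We keep a list $\fg_1,\dots,\fg_l$ of reduced ideals, empty at first. Let $\fM$ be the product of the reduced ideals in the classes $\fg_i^{2^j}$, for $i\leq l$ and $0\leq j<J$. Find \eqref{step}, and apply \Rel\ to $\fg_1,\dots,\fg_l,\fg$.

If the class of $\fg$ lies in the subgroup generated by the $\fg_i$, we can write it as $\prod\fg_i^{e_i}$ with $0\leq e_i<2^J$. The binary digits of the $e_i$ select a divisor $\fd$ of $\fM$ in the same class as $\fg$. Lemma \ref{ray} then gives \eqref{absorb} with $\alpha\equiv1\pmod q$, and we are done. Otherwise add the reduced ideal of $\fg$ to the list and start again. The subgroup at least doubles, so this happens at most $J$ times. Throughout, $\log_2N(\fM)\leq J^3$.

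To prove (3), choose a small integral ideal $\fc$ prime to $q$ in each ordinary ideal class. Choose also $\alpha_i\in A$ that give a basis of $(A/q)^\times$ modulo squares. Coordinates in this basis and square roots modulo $q$ are easily computed, one prime of $q$ at a time. Let $\fM$ be the product of all the $\fc$ and all the $(\alpha_i)$. Write $\fg=(\gamma)\fc$ and $\gamma\equiv\beta^2\prod\alpha_i^{e_i}\pmod q$ with $e_i\in\{0,1\}$. This is \eqref{absorb} with $\alpha\equiv\beta^2\pmod q$. Both $\log N(\fM)$ and $1/L(1,\chi)$ are polynomial in $|D|$ and the length of the data.
\end{proof}

\section{Quadrics}\label{S:quadrics}

The following theorem contains the quantum statement in part (2) of the Main Theorem.

\begin{thm}\label{quadric}
Let $V$ be indefinite of dimension $n\geq4$, let $C$ be a coset of a lattice in $V$, and let $t\in\Q^\times$. The equation $Q(x)=t$ has a solution in $C$ if and only if it has one in every $C_p$. With \Fac\ and \Rel, one can decide this and find a solution in polynomial time.
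\end{thm}
\begin{proof}
Choose an orthogonal basis, and rescale the basis and the equation. We may then assume that the equation is $\sum a_ix_i^2=t$, with $a_i,t\in\Z$ and $a_1,a_2>0>a_3$, and that $C\subseteq\Z^n$ is a union of classes modulo an integer $q_0$. Let $S$ be the set of primes dividing $2q_0ta_1\cdots a_n$. Outside $S$ there are local solutions, because a unimodular binary form over $\Z_p$ represents every unit. At $p\in S$ apply Lemma \ref{local}. Suppose that it finds a solution for each such $p$.

We arrange that $a_1x_1^2+a_2x_2^2$ is controlled in each of these solutions. If its valuation exceeds $v_p(t)$, then $v_p(a_ix_i^2)\leq v_p(t)$ for some $i\geq3$. Put $j=v_p(8tq_0)$. Adding $0$, $p^j$ or $2p^j$ to $x_1$ gives three values of $a_1x_1^2+a_2x_2^2$ with second difference $2a_1p^{2j}$, so one of them is controlled. Restore the equation by multiplying $x_i$ by a square root near $1$. This keeps the solution in $C_p$.

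Now fix integers $x_5,\dots,x_n$ close to their local values at all $p\in S$, such that $c=a_1(t-\sum_{i\geq5}a_ix_i^2)$ is nonzero. Multiplying $(x_1,x_2)$ by a square root near $1$ restores each local solution. Put
\[
\omega=\sqrt{-a_1a_2},\quad k=\Q(\omega),\quad u=a_1x_1+x_2\omega,\quad y=(x_3,x_4).
\]
The equation becomes $N(u)=m(y)$, with $b_1=-a_1a_3>0$ and $b_2=-a_1a_4$. Let
\[
q=|2Db_1b_2c|\cdot q_0\cdot[A:a_1\Z+\omega\Z].
\]
A prime $p\mid q$ outside $S$ divides $c$. There $m(1,0)$ is a unit, hence a value of $N(u)$ with $x_1,x_2\in\Z_p$. So at every $p\mid q$ we have a local solution in $C_p$ with $N(u)$ controlled. Approximate these by integers $x_1,\dots,x_4$, and apply Proposition \ref{key}(2). By the choice of $q$, the result is a solution in $C$.

It remains to bound $1/L(1,\chi)$. Put $l=|a_3|+1$ and $e_2'=le_2+e_3$. The number $a_2Q(e_2')=(a_2l)^2-a_2|a_3|$ lies strictly between $(a_2l-1)^2$ and $(a_2l)^2$. Hence $e_1$ and $e_2'$ span a second positive plane, whose field differs from $k$. Let $D_2$ be its discriminant and $\chi_2$ its character.

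By Landau's theorem, at most one of $L(s,\chi)$ and $L(s,\chi_2)$ has a real zero in $1-c_0/\log|DD_2|<s<1$, where $c_0>0$ is absolute. The value of the other at $s=1$ is $\gg1/\log|DD_2|$; see \cite[Theorems 11.4 and 11.7]{MV}. Run the algorithm for both planes in parallel, and stop when either finishes.
\end{proof}

The next lemma is known \cite{Cas}. We include a proof that visibly needs no hypothesis.

\begin{lemma}\label{zero}
With \Fac, one can find an isotropic vector of an indefinite space of dimension at least $5$ in polynomial time.
\end{lemma}
\begin{proof}
Diagonalize with integer coefficients, so that $a_1,\dots,a_4$ take both signs. A quaternary form over $\Q_p$ represents every nonzero number. If the coefficients and the number have valuation $0$ or $1$, the denominators needed are bounded by a fixed power of $p$. So, for an absolute constant $j$, the equation $\sum_{i\leq4}a_ix_i^2=-a_5$ is everywhere locally soluble in $(2a_1\cdots a_5)^{-j}\Z^4$. Follow the proof of Theorem \ref{quadric}, with part (1) of Proposition \ref{key} in place of part (2). This gives a rational solution.
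\end{proof}

\begin{prop}\label{five}
If $n\geq5$, then Theorem \ref{quadric} needs only \Fac.
\end{prop}
\begin{proof}
By Lemma \ref{zero} we can write the equation as $a_1x_1x_2+\sum_{i\geq3}a_ix_i^2=t$, and normalize it as before. Let $S$ be the set of primes dividing $2q_0t$ or some $a_i$. As before, we perturb the local solutions so that $x_1$ is controlled.

Choose a nonzero integer $x_1$ close to its local values, and let $x'$ be its part prime to $S$. Choose integers $x_3,\dots,x_n$ close to their local values, such that $\sum a_ix_i^2\equiv t\pmod{x'}$. This is possible because $a_3x_3^2+a_4x_4^2$ represents every unit at the primes dividing $x'$. The equation now determines $x_2$. It is integral outside $S$ and close to its local values in $S$.
\end{proof}

\section{The Main Theorem}\label{S:main}

We now prove part (1), in five claims. Let $L$ and $L'$ be the two quadratic lattices. Compare their signatures and determinants, and use (b) to compare them at the primes dividing twice the determinant. If they differ, they are not equivalent. Otherwise they lie in the same genus, and they span isometric rational spaces.

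\medskip
{\it Claim 1.} With \Fac, one can find an isometry between two isometric rational spaces $V$ and $V'$ in polynomial time.

Suppose first that $n\leq6$. By Witt's theorem it is enough to find a common nonzero value, together with vectors that represent it, and pass to the orthogonal complements. The recursion has bounded depth. The case $n=1$ is trivial. If $n=2$, apply (a) to $V'\perp\langle-a\rangle$, where $a$ is a value of $V$. If $n\geq3$, apply Lemma \ref{zero} to $V\perp-V'$. We obtain either a common nonzero value or an isotropic vector of one of the spaces. In the second case that space represents any number explicitly.

In general write $V=\langle a_1,\dots,a_n\rangle$ with small integers $a_i$. We construct signs $\epsilon_i$ and ternary lattices $T_i$, with integral Gram matrices $(\frac12b(e_j,e_l))$, such that
\[
T_{i-1}\perp\langle a_i\rangle\cong\langle\epsilon_i\rangle\perp T_i\ \text{ over }\Q,\qquad |\det T_i|\leq|a_1\cdots a_i| .
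\]
Start with $T_3=\langle a_1,a_2,a_3\rangle$. Choose $\epsilon_i$ so that $T_{i-1}\perp\langle a_i,-\epsilon_i\rangle$ is indefinite. Find a primitive isotropic vector $z$ in this lattice, and let $T_i=z^\perp/z$.

We must keep the Gram matrix of $T_i$ small. If $T_i$ is isotropic, replace it by $\langle1,-1,-\det T_i\rangle$. If not, diagonalize it over $\Q$, and let $Q^+$ be the positive form obtained by taking the absolute values of the coefficients. Then $Q^+\geq|Q|\geq1$ on the nonzero vectors of $T_i$. So a basis that is LLL-reduced for $Q^+$ has Gram entries $O(|\det T_i|)$.

The case $n=4$ now supplies each of the displayed isometries. Their product identifies $V$ with $\langle\epsilon_4,\dots,\epsilon_n\rangle\perp T_n$. Do the same for $V'$. The numbers of positive signs differ by at most $3$. After cancelling the common signs we are left with dimension at most $6$.\qed

\medskip
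From now on $L$ and $L'$ lie in one space $V$. Compute a finite set $S$ of primes, containing $2$, outside which $L_p=L'_p$ is unimodular. For $p\in S$ let $\Theta_p$ be the set of types of the elements $g\in O(V_p)$ with $gL'_p=L_p$. It is a coset of the group of types of $O(L_p)$.

\medskip
{\it Claim 2.} With high probability we can compute $\Theta_p$ in polynomial time. For each of its elements we also obtain a product of at most $2n$ reflections in small vectors which has that type and carries $L'_p$ to $L_p$.

We use the familiar trick of sampling isomorphisms by scrambling the input. Let $G$ and $G'$ be the Gram matrices of $b$ on $L$ and $L'$, and fix a high polynomial precision $p^j$. Choose $U\in\GL_n(\Z/p^j)$ uniformly, and let $G_1$ be the matrix of least residues of $U^tGU$. Use (b) to find $U_1$ with $U_1^tG_1U_1\equiv G'$, and put $X=UU_1$.

By Hensel's lemma, $X$ is congruent modulo $p^{j-v_p(2\det G)}$ to an exact solution of $X^tGX=G'$. This is an isometry $g$ with $gL'_p=L_p$. Lemma \ref{reflect} computes, from $X$, the type of $g$ and a product of reflections as required.

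Multiplying $U$ on the left by an element of $O(L_p)$ changes neither $G_1$ nor the distribution of $U$. So the distribution of $X$ is invariant under $O(L_p)$, and the type of $g$ is uniformly distributed in $\Theta_p$. Since $|\Theta_p|\leq16$, a polynomial number of samples misses an element with exponentially small probability.\qed

\medskip
{\it Claim 3.} If $L\cong L'$, then there are a sign $\eta$ and a number $\lambda$ in the group generated by $-1$ and $S$ such that $(\eta,\lambda)\in\Theta_p$ for all $p\in S$. If $n=3$, we can take $\eta=1$.

Take the determinant and the spinor norm of an isometry of $V$ that carries $L'$ to $L$. For $p\notin S$ the group $O(L_p)$ is generated by reflections in vectors on which $Q$ is a unit. So the spinor norm has even valuation there. If $n=3$, compose with $-1$ if necessary.\qed

\medskip
The search for $(\eta,\lambda)$ is linear algebra over $\mathbb F_2$. If it fails, we report that the forms are inequivalent. Suppose that it succeeds. By Claim 2 we have vectors $v_{i,p}$, for $p\in S$, with
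\begin{equation}\label{data}
\tau_{v_{1,p}}\cdots\tau_{v_{r,p}}L'_p=L_p,\qquad \prod_{i}Q(v_{i,p})\in\lambda\,\Q_p^{\times2}.
\end{equation}
The lengths of these products all have the parity given by $\eta$. By inserting repeated pairs we have made them equal to one number $r\geq2$.

\medskip
{\it Claim 4.} If $n\geq4$, then $r$ applications of Theorem \ref{quadric} give an isometry that carries $L'$ to $L$.

For $i<r$ choose a small integer $t_i$ that lies in the square class of $Q(v_{i,p})$ at each $p\in S$. Define $t_r$ by
\[
t_1t_2^{-1}t_3\cdots t_r^{\pm1}=\lambda .
\]
By \eqref{data}, $t_r$ lies in the square class of $Q(v_{r,p})$. Rescale the $v_{i,p}$ by $p$-adic square roots so that $Q(v_{i,p})=t_i$ for all $i$.

Let $S'$ be the set of primes outside $S$ that divide $t_1\cdots t_{r-1}$. For $p\in S'$ find isotropic vectors $e,f\in L_p$ with $b(e,f)=1$, and put $v_{i,p}=e+t_if$. Then $Q(v_{i,p})=t_i$. The reflection in $v_{i,p}$ sends $e$ to $-t_if$ and $f$ to $-t_i^{-1}e$. The product of the $r$ reflections therefore permutes $e$ and $f$ up to the factors $\pm\lambda^{\pm1}$, and it fixes their orthogonal complement. Since $\lambda$ is a unit at $p$, the product preserves $L_p=L'_p$.

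Fix a high polynomial precision $j$. Let $C_i$ be the set of $v\in V$ such that $v\in v_{i,p}+p^jL_p$ for $p\in S\cup S'$, and $v\in L_p$ for all other $p$. This is a coset of a lattice. It represents $t_i$ locally everywhere, since outside $S\cup S'$ the lattice is unimodular and $t_i$ is a unit. By Theorem \ref{quadric} we find $v_i\in C_i$ with $Q(v_i)=t_i$.

Put $g=\tau_{v_1}\cdots\tau_{v_r}$. At $p\in S\cup S'$ this is close to the product of the $\tau_{v_{i,p}}$, so $gL'_p=L_p$. At all other primes each factor preserves $L_p=L'_p$. Hence $gL'=L$.\qed

\medskip
{\it Claim 5.} If $n=3$, then one application of Theorem \ref{quadric} suffices.

Now $r$ is even. The even Clifford algebra $B$ of $V$ is a quaternion algebra whose reduced norm $\Nrd$ is indefinite. Let $\cO\subset B$ be the even Clifford order of $L$. For $p\in S$ the element $x_p=v_{1,p}\cdots v_{r,p}\in B_p$ acts on $V_p$ by conjugation as the product in \eqref{data}. Rescale it so that $\Nrd(x_p)=\lambda$.

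Outside $S$ the norm form of $\cO_p$ is unimodular and represents the unit $\lambda$. By Theorem \ref{quadric} we find $x\in B$ with $\Nrd(x)=\lambda$ that is close to $x_p$ for $p\in S$ and lies in $\cO_p$ for all other $p$. At those other primes $x$ is a unit of $\cO_p$, so conjugation by $x$ preserves $L_p$. Thus conjugation by $x$ carries $L'$ to $L$.\qed

\medskip
This proves part (1). The oracle \Rel\ entered only through Theorem \ref{quadric}. By Proposition \ref{five}, it is not needed when $n\geq5$.

\section{Hermitian forms}\label{S:herm}

We return to the forms of \cite{BS}. A binary hermitian form over $k$ is a quadratic form on the four-dimensional rational space $k^2$, so Theorem \ref{quadric} applies to it. The hermitian structure lets us dispense with \Rel\ when $|D|$ is not large.

\begin{prop}\label{hermrep}
For an indefinite binary hermitian form over $k$, Theorem \ref{quadric} needs only \Fac, if we allow time polynomial in $|D|$ as well as in the length of the input.
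\end{prop}
\begin{proof}
Diagonalize over $k$ and rescale, so that the form is $N(u)-\delta N(y)$ with $\delta$ a positive integer and $C\subseteq\Z[\sqrt D]^2$. This is the reduced norm of $u+yj$ in the order $\cO=A+Aj$, where $j^2=\delta$ and $j\alpha=\bar\alpha j$.

Proceed as in the proof of Theorem \ref{quadric}, with $(a_1,\dots,a_4)=(1,|D|,-\delta,\delta D)$. We obtain a modulus $q$, divisible by $2D\delta$, and a point $u_0+y_0j\in C$ that satisfies \eqref{hyp}. The coset $C$ is a union of classes modulo $q\cO$. Proposition \ref{key}(3) gives $x\in\cO$ and $\kappa=\beta/\bar\beta$ with
\[
\Nrd(x)=t,\qquad x\equiv\kappa^2u_0+y_0j\pmod{q\cO}.
\]

To remove the factor $\kappa^2$ we look for $\mu=w+zj\in\cO$ with $\Nrd(\mu)=1$ and $\mu\equiv\kappa^{-1}\pmod{q\cO}$. Write $2w=w_1+w_2\sqrt D$. The equation becomes
\[
N(2\delta z)=\delta w_1^2+\delta|D|w_2^2-4\delta .
\]
Put $q'=q^4$. At each $p\mid q$ there is the local solution $z=q'$, $w=\kappa^{-1}\sqrt{1+\delta q'^2}$, where the square root is taken near $1$. Apply Proposition \ref{key}(3) with modulus $q'$. The prescribed residue of $2\delta z$ is now $0$, so the uncontrolled factor has no effect on it. We get $z\in qA$ and $w\in A$ with $w\equiv\kappa^{-1}\pmod q$, as required.

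Since $\kappa\bar\kappa=1$,
\[
\mu x\mu\equiv\kappa^{-1}(\kappa^2u_0+y_0j)\kappa^{-1}=u_0+y_0j\pmod{q\cO}.
\]
Thus $\mu x\mu$ is a solution in $C$.
\end{proof}

The next theorem contains part (3) of the Main Theorem. With $f=f'$ it also constructs elements of the unitary group of $f$ with a prescribed reduction, whenever such elements exist.

\begin{thm}
Let $f$ and $f'$ be indefinite integral binary hermitian forms on $A^2$, let $g_0\in M_2(A)$, and let $q\geq1$. With \Fac\ and \Rel, one can decide in polynomial time whether some $g\in\GL_2(A)$ with $g\equiv g_0\pmod q$ transforms $f$ into $f'$, and find one if so. The oracle \Fac\ suffices if we allow time polynomial in $|D|$.
\end{thm}
\begin{proof}
Write $f(v)=v\Phi v^*$ and $h(w,v)=w\Phi v^*$ for row vectors. Let $\Phi'=\left(\begin{smallmatrix}a&\nu\\ \bar\nu&c\end{smallmatrix}\right)$ be the matrix of $f'$. We may assume that $\det\Phi=\det\Phi'$ and, after an elementary change of basis, that $a\neq0$. Try each of the at most six units $\epsilon$ as the determinant of $g$.

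The rows $v,w$ of $g$ must satisfy
\[
f(v)=a,\qquad h(w,v)=\bar\nu,\qquad \det(v,w)=\epsilon .
\]
Comparing determinants shows that these conditions imply $f(w)=c$. If $\Phi v^*=(r_1,r_2)^t$, put $v^\dagger=(-r_2,r_1)$. Then $h(v^\dagger,v)=0$ and $\det(v,v^\dagger)=f(v)$. So when $f(v)=a$, the last two conditions have the unique solution $w=(\bar\nu v+\epsilon v^\dagger)/a$.

This expression is $\Q$-linear in $v$. The condition $g\in g_0+qM_2(A)$ therefore either fails for all $v$, or says that $v$ lies in a computable coset of a lattice. Solve $f(v)=a$ in this coset by Theorem \ref{quadric} or Proposition \ref{hermrep}.
\end{proof}

\begin{cor}\label{ternary}
For indefinite ternary forms that become isotropic over $k$, part \textup{(1)} of the Main Theorem needs only \Fac, in time polynomial in $|D|$ and the length of the input.
\end{cor}
\begin{proof}
The algebra $B$ of Claim 5 is split by $k$, so its norm form is isometric to $N(u)-\delta N(y)$ for some $\delta>0$. Up to norms of elements, $\delta$ is the norm of an ideal class representative times the product of the primes $p\nmid D$ that ramify in $B$. Find $\delta$ by trying each class and comparing Hilbert symbols, and find the isometry by Claim 1. Then use Proposition \ref{hermrep} in Claim 5.
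\end{proof}

\section{Factoring}\label{S:factor}

It remains to show that \Fac\ cannot be avoided. Reductions of this kind appear in Hartung's thesis \cite{Ha}. The following one works for all $n\geq3$ at once.

Let $q$ be odd, and let the integer $a$ be the square of a unit modulo $q$. Put
\[
Q_a=qx_1x_2+ax_2^2+x_3^2+\dots+x_n^2 .
\]
If $p\mid q$, then $a$ is the square of a unit in $\Z_p$, and rescaling $x_1$ and $x_2$ turns $Q_a$ into $Q_1$. If $p\nmid q$, then $qx_1x_2+ax_2^2$ is a hyperbolic plane over $\Z_p$. So $Q_a$ and $Q_1$ lie in the same genus.

At each prime the lattice splits off either a hyperbolic plane or, with $p$ odd, a unimodular binary form. Hence every local unit is the spinor norm of a rotation of the lattice, and the genus is a single spinor genus. By Eichler's theorem, $Q_a$ and $Q_1$ are equivalent.

Suppose that we are given $g\in\GL_n(\Z)$ with $Q_1(gx)=Q_a(x)$. Modulo $q$ both forms have the radical spanned by the first basis vector. Let $g'$ be the matrix induced by $g$ on the quotient by this radical. Then $(\det g')^2\equiv a\pmod q$. Thus an algorithm for part (1) extracts square roots modulo $q$, and by Rabin's argument \cite{Ra} it factors $q$ in randomized polynomial time. This completes the proof of the Main Theorem.

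\end{document}
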